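\documentclass{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[subsection]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\bfQ}{\mathbf{Q}}
\newcommand{\frakH}{\mathfrak{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\tp}[1]{{}^t{#1}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Lie}{Lie}
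\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Values of nearly holomorphic modular forms]{On the algebraic independence of values of nearly holomorphic Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the holomorphic parts of nearly holomorphic Siegel modular forms of degree $n$, together with their images under the Siegel operator, take at least $2n-1$ algebraically independent values at any point satisfying a mild Diophantine condition.
As an application, we obtain an analogue of Nesterenko's theorem for theta series of degree $n$ at algebraic parameters, with a transcendence degree that grows with $n$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Algebraicity and transcendence of special values}
The arithmetic of nearly holomorphic modular forms rests on their rational structure.
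Shimura \cite{Sh} used it to show that their CM values, and critical values of standard $L$-functions, are algebraic up to periods.
For vector valued forms this theory has been developed in \cite{HPSS}, \cite{Ho} and \cite{HK}.
The complementary problem is to decide how many of the values of such forms are algebraically independent.

In degree one, Chudnovsky \cite{Ch} proved that at least two of $E_2(\tau),E_4(\tau),E_6(\tau)$ are algebraically independent, and Nesterenko \cite{Ne} proved that all three are so when $e^{2\pi\I\tau}$ is algebraic.
The search for such theorems in several variables motivated the work of Zudilin \cite{Zu}, Bertrand--Zudilin \cite{BZ}, Pellarin \cite{Pe} and Fonseca \cite{Fo1}; see the survey \cite{Fo2}.
These papers determine the differential equations and the algebraic relations satisfied by the functions.
About the values much less is known.
To our knowledge, no lower bound tending to infinity with the degree has been proved at multiplicatively independent algebraic $q$-parameters, or at the algebraic period matrices of simple abelian varieties without complex multiplication.
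(The recent results on CM periods quoted in \cite{CM} concern abelian varieties over $\overline{\bbQ}$, and we do not use them.)
In this paper we prove such bounds.

\subsection{Values of nearly holomorphic Siegel modular forms}
Let $\frakH_n$ be the Siegel upper half space.
For $z\in\frakH_n$, $\xi\in\bbC^n$ and $\alpha\in\bbZ_{\geq0}^n$, put
\begin{gather*}
\theta(z,\xi)=\sum_{k\in\bbZ^n}\exp(\pi\I\,\tp{k}zk+\tp{k}\xi),\qquad
\theta_\alpha(z)=\sum_{k\in\bbZ^n}k^\alpha\exp(\pi\I\,\tp{k}zk),\\
\theta^*_\alpha(z)=\partial_\xi^\alpha\Bigl(\theta(z,\xi)\exp\bigl(-\tp{\xi}(8\pi\im z)^{-1}\xi\bigr)\Bigr)\Big|_{\xi=0}.
\end{gather*}
The $\theta_\alpha^*$ with $|\alpha|=\ell$ are the components of a $\bbQ$-rational nearly holomorphic modular form of weight $\det^{1/2}\otimes\Sym^\ell$, and the $\theta_\alpha$ are their holomorphic parts.
Set
\[
K(z)=\bbQ(\theta_\alpha(z)\mid\alpha\in\bbZ_{\geq0}^n),\qquad K^*(z)=\bbQ(\theta^*_\alpha(z)\mid\alpha\in\bbZ_{\geq0}^n).
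\]
Products of two of these forms have integral weight, so our lower bounds also hold for the values of $\bbQ$-rational forms of integral weight.

Let $n\geq2$ and write
\[
z=\begin{pmatrix}z'&u\\ \tp{u}&z_{nn}\end{pmatrix},\qquad z_s=\begin{pmatrix}z'&u\\ \tp{u}&z_{nn}+s\end{pmatrix},\qquad z'\in\frakH_{n-1}.
\]
The field $K(z')$ is generated by the values at $z'$ of the images of the $\theta_\alpha$ under the Siegel operator.

Identify $\bbR^{2n}$ with $\bbC^n$ by $(a,b)\mapsto a+zb$, and let $J_z\in\Mat_{2n}(\bbR)$ be multiplication by $\I$.
Let $e_n$ be the last standard basis vector of $\bbZ^n$, and let $\delta=(e_n,0)\in\bbZ^{2n}$ be the corresponding period of $A_z=\bbC^n/(\bbZ^n+z\bbZ^n)$.

\begin{dfn}\label{singular}
The point $z$ is \emph{singular} if there is $\varepsilon>0$ such that, for all sufficiently large $H$, some non-zero $\psi\in\Mat_{2n}(\bbZ)$ satisfies
\[
\psi\delta=0,\qquad \|\psi\|\leq H,\qquad \|\psi J_z-J_z\psi\|\leq\exp(-H^\varepsilon).
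\]
\end{dfn}

Thus $z$ is singular when $\delta$ is a period of a proper abelian subvariety of $A_z$, or is exponentially close to being one at every scale.
Some condition is necessary in what follows, since $\trdeg K(z)K(z')\leq3$ for $z=\tau\mathbf{1}_n$.

\begin{thm}[Theorem \ref{main}]
If $z\in\frakH_n$ is non-singular, then
\[
\trdeg K(z)K(z')\geq 2n-1,\qquad \trdeg K^*(z)K^*(z')\geq 2n-3.
\]
If moreover $s$ is a real irrational number that is not a Liouville number, then
\[
\trdeg K(z)K(z_s)\geq 2n-1.
\]
\end{thm}

Neither $\pi$ nor the entries of $z$ are adjoined to these fields.
By Proposition \ref{examples}, the theorem applies in each of the following cases:
\begin{itemize}
\item $z$ has algebraic entries and $A_z$ is simple.
\item $z'$ and $z_{nn}$ are arbitrary, and $u=z'\beta_1+\beta_2$, where $1$ and the entries of $\beta_1,\beta_2$ are real algebraic numbers linearly independent over $\bbQ$.
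\item $n=2$ and $u\notin\bbQ+\bbQ z'$.
\end{itemize}

The proof starts from the fact that $A_z$, $A_{z'}$ and $A_{z_s}$ are quotients of one complex Lie group, namely $\bbC^n$ modulo a lattice of rank $2n-1$.
This group has only one non-compact real direction.
As a result, the matrix of Taylor coefficients of $\theta(z,x+y)\theta(z',x'-y')$ is approximated within roughly $\exp(-N^2)$ by matrices of rank $O(N)$; here $x',y'$ are the first $n-1$ coordinates of $x,y$.
A multiplicity estimate shows that its truncation at order $O(T)$ nevertheless has rank at least a constant times $T^n$.
We obtain polynomials of size about $T$ with values about $\exp(-T^{2n})$, and Philippon's criterion applies.

\subsection{Theta series at algebraic parameters}
Let $q_{ij}$, for $1\leq i\leq j\leq n$ and $(i,j)\neq(n,n)$, be multiplicatively independent positive real algebraic numbers.
Assume that $-\sum_{i\leq j<n}k_ik_j\log q_{ij}$ is a positive definite form on $\bbR^{n-1}$.
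Put
\[
F_\alpha(t)=\sum_{k\in\bbZ^n}k^\alpha\, t^{k_n^2}\prod_{(i,j)\neq(n,n)}q_{ij}^{k_ik_j},\qquad K_t=\bbQ(F_\alpha(t)\mid\alpha\in\bbZ_{\geq0}^n).
\]
These series converge in a disc $|t|<r_0$, where $r_0$ is the radius of convergence of $F_0$.

\begin{thm}[Theorem \ref{q_series}]
Let $n\geq2$.
\begin{enumerate}
\item For every $t$ with $0<|t|<r_0$, one has $\trdeg K_tK_0\geq2n-1$.
\item If in addition $t$ is algebraic and $t/|t|$ is not a root of unity, then $\trdeg K_t\geq n$.
\item If $n\geq3$, then $\trdeg K_t\geq n$ for all $t\in[0,r_0)$ with at most one exception.
\end{enumerate}
\end{thm}

We do not expect these bounds to be sharp: the generalized period conjecture suggests quadratic growth in $n$ at Hodge generic points (see \cite{Fo1}).
We also leave open the singular points, and the field $K(z)$ alone at a general non-singular point.

\subsection*{Notation}
Transcendence degrees are taken over $\bbQ$.
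For a vector or a matrix, $\|\cdot\|$ is the largest absolute value of an entry, and $Z[k]=\tp{k}Zk$.
The \emph{size} of an integer polynomial is the maximum of its degree and the logarithms of the absolute values of its non-zero coefficients.
We use the symplectic form $E((a,b),(a',b'))=\tp{a}b'-\tp{b}a'$.
Implied constants never depend on the parameter $T$.

\section{Taylor coefficients of theta functions}

In this section, we write the numbers $\theta_\alpha(z)$ and $\theta^*_\alpha(z)$ as polynomials in finitely many parameters.
We need to know that all nearby specializations of the parameters again come from theta functions.
The results are a local form of the theory in \cite{BZ} and \cite{Fo1}, and we give direct proofs.

\subsection{A family of theta functions}
Put $\calT_n=\bbC^\times\times\frakH_n\times\GL_n(\bbC)\times\Sym_n(\bbC)$, a manifold of dimension $D=2n^2+n+1$.
For $p=(c,z,g,Q)\in\calT_n$, set
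\[
\varphi_p(\xi)=c\,\theta(z,g\xi)\exp(Q[\xi]/2),\qquad t_\alpha(p)=\partial^\alpha\varphi_p(0).
\]
Since $\varphi_p$ is even, $t_\alpha=0$ for odd $|\alpha|$.

\begin{lem}\label{family}
The following statements hold.
\begin{enumerate}
\item For every $p$, the numbers $t_\alpha(p)$ generate a field of transcendence degree at most $D$.
\item The differentials $dt_\alpha$ span the cotangent space at every point.
\item There are holomorphic vector fields $D_{ij}$ on $\calT_n$ such that $D_{ij}\varphi_p=\partial_i\partial_j\varphi_p$.
\end{enumerate}
\end{lem}
\begin{proof}
Statement (1) is essentially due to Barsotti \cite{Bar}.
The function $\varphi=\varphi_p$ defines a symmetric theta divisor $\Theta$ on a principally polarized abelian variety $X$.
The pair $(X,\Theta)$ and the invariant vector fields $\partial_1,\ldots,\partial_n$ are defined over an algebraically closed field $k\subset\bbC$ of transcendence degree at most $n(n+1)/2+n^2$.

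Let $f_\nu\in k(X)$ be local equations of $\Theta$.
The functions $\partial_i\partial_j\log(\varphi/f_\nu)$ form a cochain of regular functions on $X_\bbC$, and its coboundary is $k$-rational.
Since \v{C}ech cohomology commutes with field extension, this cochain is $k$-rational up to an additive constant.
Elements of $k(X)$ regular at the origin have Taylor series in $k[[\xi]]$.
Hence $\varphi=e^{P}f$, where $f\in k[[\xi]]$ and $P$ is a polynomial of degree at most two.
The linear part $P_1$ of $P$ satisfies $e^{2P_1(\xi)}f(\xi)=f(-\xi)$, so it is $k$-rational.
There remain $1+n(n+1)/2$ coefficients of $P$, and (1) follows.

By the heat equation, differentiating $\varphi_p$ along a tangent vector at $p$ amounts to applying to $\theta(z,\xi)$ an operator
\[
c'+a(\partial)+\tp{\xi}b\,\partial+q(\xi),
\]
where $c'\in\bbC$, $b\in\Mat_n(\bbC)$, and $a,q$ are quadratic forms.
This identifies the tangent space with the space of quadruples $(c',a,b,q)$, holomorphically in $p$.
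The product rule shows that $\partial_i\partial_j\varphi_p$ is obtained from such an operator, which proves (3).

Suppose that the operator kills $\theta(z,\xi)$.
Translating $\xi$ by $2\pi\I\,\bbZ^n$ gives first $q=0$ and then $b\,\partial\theta=0$.
The Fourier expansion now gives $bk=0$ and $c'+a(k)=0$ for all $k\in\bbZ^n$.
So the operator is zero, which proves (2).
\end{proof}

\subsection{Degrees and heights}

\begin{prop}\label{parameters}
Let $p_0\in\calT_n$.
There are a Zariski closed set $\calV\subset\bbC^e$ defined over $\bbQ$, a holomorphic map $h=(h_1,\ldots,h_e)$ defined near $p_0$, and a positive integer $d$ with the following properties.
\begin{enumerate}
\item $\calV$ is smooth at $h(p_0)$, and $h$ maps a neighbourhood of $p_0$ biholomorphically onto a neighbourhood of $h(p_0)$ in $\calV$.
\item Each $h_i(p_0)$ is algebraic over the field generated by the $t_\alpha(p_0)$.
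\item One has $d^{|\alpha|+1}t_\alpha=P_\alpha(h)$, where $P_\alpha$ is an integer polynomial of degree $O(|\alpha|+1)$ and size $O((|\alpha|+1)\log(|\alpha|+2))$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{family} (2), some $D$ of the $t_\alpha$ form a coordinate system $\mathbf{t}$ on a connected neighbourhood $\Omega$ of $p_0$.
Fix $\alpha$.
By Lemma \ref{family} (1), each point of $\Omega$ is a zero of $P(\mathbf{t},t_\alpha)$ for some non-zero integer polynomial $P$.
By Baire's theorem, one of these functions vanishes identically.
Thus $t_\alpha$ is algebraic over $\bbQ(\mathbf{t})$.

Let $\mathcal{S}$ be the finite set consisting of $t_0$ and the components of all $D_{ij}\mathbf{t}$.
Its elements are among the $t_\alpha$.
Let $R_0$ be the integral closure of $\bbQ[\mathbf{t}]$ in the field $\bbQ(\mathbf{t},\mathcal{S})$.
The elements of $R_0$ are meromorphic and locally bounded on $\Omega$, hence holomorphic.
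They define a holomorphic section $\sigma$, over $\mathbf{t}(\Omega)$, of the finite map $(\operatorname{Spec}R_0)(\bbC)\to\bbC^D$.

A normal variety is analytically irreducible at every point.
Therefore the image of $\sigma$ is open, and the finite map is \'etale at $x=\sigma(\mathbf{t}(p_0))$.
The elements of $\mathcal{S}$ are rational functions that are holomorphic at $x$, so they are regular there.
Hence there is $f\in R_0$ with $f(p_0)\neq0$ such that $R=R_0[1/f]$ contains $\mathcal{S}$ and is \'etale over $\bbQ[\mathbf{t}]$.
Since $D_{ij}$ maps $\bbQ[\mathbf{t}]$ into $R$, it maps $R$ into $R$.

Take generators $h_1,\ldots,h_e$ of the $\bbQ$-algebra $R$, and let $\calV=(\operatorname{Spec}R)(\bbC)$.
Then (1) and (2) hold.
Each non-zero $t_\alpha$ arises from $t_0$ by applying $|\alpha|/2$ of the derivations $D_{ij}$, and the $D_{ij}h_l$ are fixed polynomials in $h$.
Induction on $|\alpha|$ gives (3).
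\end{proof}

\section{A multiplicity estimate}

In this section, we bound the order of vanishing of derivatives of a theta function along a linear subspace.
The argument is that of Philippon \cite{Ph2} and W\"ustholz \cite{Wu}.
We carry it out because we need large degree along the fibres of a non-split vector extension and bounded degree along its base.

\subsection{The universal vector extension}
Let $Z\in\frakH_m$ and $X=A_Z$.
On $\bbC^{2m}=\{(a,b)\}$ we use the linear coordinates
\[
\xi=2\pi\I(a+Zb),\qquad \eta=b.
\]
Put $F=\{\xi=0\}$.
The group $G=\bbC^{2m}/\bbZ^{2m}$ is the universal vector extension of $X$, with vector part $F$.
For an abelian subvariety $B\subset X$, put $H_B=H_1(B,\bbC)\subset\bbC^{2m}$.

Completing the $\eta$-space to $\mathbb{P}^m$ gives the usual smooth projective compactification $\overline{G}$ of $G$; see \cite{Se}.
It is the projective bundle of an extension of trivial bundles on $X$.
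Let $L$ be the pullback of the theta class, and let $L_\infty$ be the class of the divisor at infinity.
Then $L$ and $L_\infty$ are nef, $L^{m+1}$ and $L_\infty^{m+1}$ are numerically trivial, and $\ell L+TL_\infty$ is ample for $\ell,T\geq1$.

The sections of $\ell L+TL_\infty$ form the space $R_{\ell,T}$ of entire functions $f(\xi,\eta)$ that are polynomials of degree at most $T$ in $\eta$ and satisfy
\[
f(\xi+2\pi\I(a+Zb),\eta+b)=\exp(-\pi\I Z[b]-\tp{b}\xi)^{\ell}f(\xi,\eta),\qquad (a,b)\in\bbZ^{2m}.
\]
For example, $\theta(Z,\xi)\in R_{1,0}$.

Fix a subspace $W\subset\bbC^{2m}$ of dimension $m$.
We write $\partial_W^\alpha$ for monomials in the derivations along a basis of $W$.

\begin{lem}\label{translate}
Let $f\in R_{1,T}$, $v_0\in\bbC^{2m}$ and $S\geq0$.
The ideal sheaf on $G$ generated by the functions $\partial_W^\alpha f(\,\cdot+v_0)$ with $|\alpha|\leq S$ is generated by elements of $R_{3,T}$.
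\end{lem}
\begin{proof}
For all $v\in\bbC^{2m}$ and $c\in\bbC^m$, the function
\[
f(\,\cdot+v)\,\theta(Z,\xi-\xi(v)+c)\,\theta(Z,\xi-c)
\]
lies in $R_{3,T}$.
So do its derivatives in $v$ along $W$, of order at most $S$, at $v=v_0$.
At a given point, $c$ can be chosen so that both theta factors are non-zero.
The lemma now follows from Leibniz's rule.
\end{proof}

\subsection{Obstructing abelian subvarieties}

\begin{prop}\label{zero_estimate}
There are positive integers $c_0,c_1$, depending only on $m$, with the following property.
Let $T\geq1$ and $0\neq f\in R_{1,T}$, and suppose that $\partial_W^\alpha f(0)=0$ for $|\alpha|\leq c_1T$.
Then there is an abelian subvariety $B\neq X$ with $\deg_LB\leq c_0T^m$ such that
\[
\dim(W\cap H_B)>\dim B\qquad\text{or}\qquad W\subset H_B+F.
\]
\end{prop}
\begin{proof}
Put $\calL=3L+TL_\infty$, so that $\calL^{2m}=\binom{2m}{m}3^mm!\,T^m$.
Set
\[
c_0=\binom{2m}{m}3^m(m!)^2,\qquad S=(c_0+1)T,\qquad c_1=2m(c_0+1).
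\]
For $0\leq i\leq2m$, let $N_i\subset G$ be the common zero set of the $\partial_W^\alpha f$ with $|\alpha|\leq iS$.
These sets are Zariski closed by Lemma \ref{translate}, and $0\in N_{2m}\subset\cdots\subset N_0\neq G$.
So $\dim N_i=\dim N_{i+1}$ for some $i$.
Let $N$ be a component of $N_{i+1}$ of this dimension, and put
\[
\Sigma=\{g\in G\mid g+N\subset N_i\}.
\]
For $g\in\Sigma$, the translate $g+N$ is a component of $N_i$.
Hence $\Sigma$ is a finite union of cosets of the stabilizer of $N$.
The identity component $G'\neq G$ of this stabilizer is a component of $\Sigma$.

The set $\Sigma$ is defined by the ideal $\mathcal{I}$ generated by the $\partial_W^\alpha f(\,\cdot+v)$, where $|\alpha|\leq iS$ and $v$ lies over $N$.
Since $G'+N\subset N_{i+1}$, every section of $\mathcal{I}$ vanishes on $G'$ together with its $W$-derivatives of order at most $S$.
Let $\calO$ be the local ring of $G$ along $G'$, and put $r=\dim W/(W\cap\Lie G')$.
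Expand along $r$ vectors of $W$ that are independent modulo $\Lie G'$.
This gives a local homomorphism
\[
\calO/\mathcal{I}\longrightarrow\bbC(G')[X_1,\ldots,X_r]/(X_1,\ldots,X_r)^{S+1}.
\]
It is bijective on residue fields and surjective on cotangent spaces, hence surjective.
So the length of $\calO/\mathcal{I}$ is at least $\binom{S+r}{r}\geq S^r/m!$.

By Lemma \ref{translate}, $\mathcal{I}$ contains a system of parameters of $\calO$ consisting of sections of $\calL$.
Intersect their divisors one at a time, discarding at each step the components that do not contain $G'$.
Since $\calL$ is ample, we obtain
\[
\operatorname{length}(\calO/\mathcal{I})\cdot(\calL^{\dim G'}\cdot\overline{G'})\leq\calL^{2m}.
\]
Let $B$ be the image of $G'$ in $X$, and put $b=\dim B$ and $v=\dim(G'\cap F)$.
The general fibre of $\overline{G'}\to B$ is a linear space of dimension $v$.
By nefness, $\calL^{b+v}\cdot\overline{G'}\geq T^v\deg_LB$.
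Therefore
\[
S^rT^v\deg_LB\leq c_0T^m.
\]
In particular $\deg_LB\leq c_0T^m$.
Since $S>c_0T$, either $r+v<m$, or $r=0$ and $v=m$.

In the second case, $G'$ is the inverse image of $B$.
Then $B\neq X$ and $W\subset\Lie G'=H_B+F$.

Consider the first case.
The kernel of $G'\to B$ is a vector group, so $G'$ and $B$ have the same fundamental group.
Hence $H_B\subset\Lie G'$, with codimension $v-b$.
It follows that
\[
\dim(W\cap H_B)\geq(m-r)-(v-b)>b.
\]
As $\dim W=m$, this also shows that $B\neq X$.
\end{proof}

\section{Non-singular points}

In this section, we study abelian subvarieties of polynomially bounded degree at points exponentially close to $z$.
To replace approximate linear algebra by exact linear algebra, we use a variant of Robinson's field of asymptotic numbers \cite{LR}.

\subsection{Complex subspaces}
Let $\calU$ be a non-principal ultrafilter on the positive integers.
``For almost all $T$'' means for all $T$ in a member of $\calU$.
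A real sequence $(x_T)$ is \emph{moderate} if for every $\varepsilon>0$ one has $|x_T|\leq\exp(T^\varepsilon)$ for almost all $T$.
It is \emph{negligible} if for some $\varepsilon>0$ one has $|x_T|\leq\exp(-T^\varepsilon)$ for almost all $T$.

A moderate sequence that is not negligible has a moderate inverse.
So the moderate sequences modulo the negligible ones form an ordered field $\bfR\supset\bbR$.
Put $\bfC=\bfR(\I)$.
Let $\bfQ\subset\bfR$ be the subfield represented by sequences of rational numbers whose numerators and denominators are bounded by a power of $T$.
Such a sequence is zero in $\bfR$ only if it is zero for almost all $T$.

Let $Z\in\frakH_m$, and identify $\bfR^{2m}$ with $\bfC^m$ by $(a,b)\mapsto a+Zb$.
We call a $\bfQ$-subspace $U\subset\bfQ^{2m}$ \emph{complex} if $U_\bfR=U\otimes_\bfQ\bfR$ is stable under $J_Z$.
The form $E(v,J_Zv)$ remains definite over $\bfR$.
So, for complex $U$, the $E$-orthogonal space $U^\perp$ is a complex complement of $U$.
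The projector $\psi_U\in\Mat_{2m}(\bfQ)$ onto $U$ along $U^\perp$ is self-adjoint for $E$ and commutes with $J_Z$.

For $z\in\frakH_n$, consider the condition
\begin{equation}\label{N}\tag{N}
\text{no proper complex subspace of $\bfQ^{2n}$ contains $\delta$.}
\end{equation}
Equivalently, no non-zero complex subspace lies in $\delta^\perp=\{(a,b)\mid b_n=0\}$.

\begin{lem}\label{N_lemma}
The point $z$ is non-singular if and only if \eqref{N} holds for some $\calU$.
\end{lem}
\begin{proof}
Taking kernels and projectors, we see that \eqref{N} fails exactly when some non-zero $\psi\in\Mat_{2n}(\bfQ)$ kills $\delta$ and commutes with $J_z$.
If $z$ is singular, Definition \ref{singular} with $H=T$ gives such a $\psi$ for every $\calU$.

Let $z$ be non-singular.
For each $j$, choose $H_j\geq j^j$ such that the conditions of Definition \ref{singular} have no solution for $\varepsilon=1/j$ and $H=H_j$.
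Put $T_j=\lfloor H_j^{1/\sqrt{j}}\rfloor$, and take $\calU$ containing $\{T_j\mid j\geq1\}$.
For fixed $C,\varepsilon>0$ and large $j$, we have $T_j^C\leq H_j$ and $T_j^\varepsilon\geq H_j^{1/j}$.
If \eqref{N} failed, clearing the denominators of $\psi$ would contradict the choice of $H_j$ for some $j$.
\end{proof}

\subsection{Examples}
We call a finite family of real numbers $(x_i)$ \emph{Diophantine} if there is $\kappa$ such that $|\sum k_ix_i|\geq(1+\|k\|)^{-\kappa}$ for every non-zero integer vector $k$.
Such a family is linearly independent over $\bfQ$, for every $\calU$.
A $\bbQ$-linearly independent family of real algebraic numbers is Diophantine by Liouville's inequality.
A $\bbQ$-linearly independent family of logarithms of positive algebraic numbers is Diophantine by the theorem of Baker and Feldman \cite[Theorem 3.1]{Ba}.

\begin{prop}\label{examples}
The point $z$ is non-singular in each of the following cases.
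\begin{enumerate}
\item $z$ has algebraic entries, and $\delta$ is not a period of a proper abelian subvariety of $A_z$.
\item $u=z'\beta_1+\beta_2$ with $\beta_1,\beta_2\in\bbR^{n-1}$, and $(1,\beta_1,\beta_2)$ is Diophantine.
\item $n=2$ and $u\notin\bbQ+\bbQ z'$.
\item The $z_{ij}$ with $i\leq j$ and $(i,j)\neq(n,n)$ are purely imaginary, and their imaginary parts form a Diophantine family.
\end{enumerate}
In case (4), if $n\geq3$ and $z_{nn}$ is also purely imaginary, then $\bfQ^{2n}$ has no complex subspace of dimension two, for any $\calU$.
\end{prop}
\begin{proof}
(1) The entries of $J_z$ are algebraic.
By Liouville's inequality, a matrix $\psi$ as in Definition \ref{singular} commutes with $J_z$ once $H$ is large.
Its kernel gives a proper abelian subvariety with period $\delta$.

(2) Write $x=(x',x_n)\in\bfC^n$.
At $x=a+zb$ with $b_n=0$, the $\bfC$-linear form $x_n-\tp{\beta_1}x'$ takes the value
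\begin{equation}\label{form}
a_n-\tp{\beta_1}a'+\tp{\beta_2}b'\in\bfR.
\end{equation}
Hence it vanishes on every complex subspace contained in $\delta^\perp$.
By hypothesis, \eqref{form} has no non-trivial zero over $\bfQ$.

(3) A non-zero complex subspace of $\delta^\perp$ has dimension two, so it spans the kernel of \eqref{form}.
This forces $\beta_1,\beta_2\in\bfQ$.
One of the two numbers, say $\beta$, is irrational.
Let $d_j$ be the denominators of its convergents.
A fraction with denominator less than $d_j$ has distance at least $1/(2d_j^2)$ from $\beta$.
So $\beta\notin\bfQ$ when $\calU$ contains the set of integers $\lfloor\exp\sqrt{\log d_j}\rfloor$.

(4) On $\delta^\perp$ the map $(a,b)\mapsto a+zb$ does not involve $z_{nn}$, so neither does \eqref{N}.
We may thus assume that $z=\I y$ with $y$ real.
Then $J_z(a,b)=(-yb,y^{-1}a)$.
Let $U$ be complex.
Since $\psi_U$ is self-adjoint and commutes with $J_z$, we have
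\[
\psi_U=\begin{pmatrix}\tp{\rho}&\rho_1\\ \rho_2&\rho\end{pmatrix},\qquad
\sum_ky_{ik}\rho_{kj}=\sum_ky_{jk}\rho_{ki}\quad(i<j).
\]
Suppose that $y_{nn}$ does not occur in the equation for $(i,j)$.
Linear independence over $\bfQ$ then shows that columns $i$ and $j$ of $\rho$ vanish off the diagonal, and that $\rho_{ii}=\rho_{jj}$.

If $U\subset\delta^\perp$, the last row of $\rho$ is zero, so $y_{nn}$ occurs in no equation.
Then $\rho=0$ and $\dim U=\operatorname{tr}\psi_U=0$.
This proves \eqref{N}.

Now let $n\geq3$ and $\dim U=2$.
The equations with $j<n$ give $\rho_{ni}=0$ for $i<n$.
Again $y_{nn}$ occurs nowhere, so $\rho$ is a scalar, equal to $1/n$ by taking traces.
As $2/n\neq1$, the identity $\psi_U^2=\psi_U$ gives $\rho_1=\rho_2=0$, and then $1/n^2=1/n$.
This is impossible.
\end{proof}

\subsection{The common lattice of rank $2n-1$}\label{setting}
From here to the end of \S\ref{proof_main}, we fix $z\in\frakH_n$ with $n\geq2$, and an ultrafilter $\calU$ for which \eqref{N} holds.
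We also fix a second point $w\in\frakH_{n_2}$ of one of two types:
\begin{itemize}
\item[(I)] $w=z'$ and $n_2=n-1$.
\item[(II)] $w=z_s$ and $n_2=n$. Here either $s\in\bbR$ and $s\notin\bfQ$, or $s\notin\bbR$ and $\bfQ^{2n}$ has no complex subspace of dimension two with respect to $z$.
\end{itemize}
Put $m=n+n_2$ and $Z=\operatorname{diag}(z,w)$.
Write $V=\bfQ^{2m}=V_1\oplus V_2$ accordingly.
Let $\pr$ be the projection onto the first $n_2$ of $n$ coordinates, and set
\[
Y=\{((a,b),(\pr a,\pr b))\mid(a,b)\in\bfQ^{2n},\ b_n=0\}\subset V.
\]
Then $\dim Y=2n-1\leq m$.
In $V_\bfR=\bfC^m$, the space $Y_\bfR$ is a real hyperplane of the complex space
\[
\Delta=\{(x,\pr x)\mid x\in\bfC^n\}.
\]
In particular, $Y_\bfR\cap J_ZY_\bfR$ has codimension one in $Y_\bfR$.

\begin{lem}\label{Y_lemma}
No non-zero complex subspace of $V$ is contained in $Y$, and no proper complex subspace of $V$ contains $Y$.
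\end{lem}
\begin{proof}
The projection to $V_1$ maps $Y$ isomorphically onto $\delta^\perp$ and takes complex subspaces to complex subspaces.
So the first assertion follows from \eqref{N}.

Let $U\supset Y$ be complex, and put $U_1=U\cap V_1$.
Then $U_\bfR\supset\Delta$, so $V_1/U_1\cong V/U$.
It suffices to prove $U_1=V_1$.
In case (I) we have $(\delta,0)\in Y$, and \eqref{N} applies.

In case (II), suppose $U_1\neq V_1$.
By \eqref{N}, the class $\overline{\delta}\in V_1/U_1$ is non-zero.
The vector $((0,e_n),(0,e_n))\in V$ equals $(ze_n,ze_n+se_n)$ in $\bfC^m$, which is congruent to $(-se_n,0)$ modulo $\Delta$.
Hence $s\overline{\delta}$ also lies in the $\bfQ$-space $V_1/U_1$.
If $s$ is real, this gives $s\in\bfQ$, contrary to (II).
Otherwise $\overline{\delta}$ and $s\overline{\delta}$ span a plane whose inverse image in $V_1$ is complex and contains $\delta$.
By \eqref{N}, this plane is all of $V_1/U_1$.
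Then $U_1^\perp\subset V_1$ has dimension two, again contrary to (II).
\end{proof}

We write $F$ also for the kernel of the $\bfC$-linear map $V_\bfC\to\bfC^m$, $(a,b)\mapsto a+Zb$.

\begin{prop}\label{stable}
Let $W\subset V_\bfC$ be a subspace of dimension $m$ whose image in $\bfC^m$ is $\Delta$.
Suppose that $\dim(W\cap Y_\bfC)\geq m-1$.
Then every complex subspace $U\neq V$ satisfies
\[
\dim(W\cap U_\bfC)\leq\tfrac12\dim U\qquad\text{and}\qquad W\not\subset U_\bfC+F.
\]
\end{prop}
\begin{proof}
If $W\subset U_\bfC+F$, then $\Delta\subset U_\bfR$.
Hence $Y\subset U$, contradicting Lemma \ref{Y_lemma}.

Put $\dim U=2b$ and suppose that $\dim(W\cap U_\bfC)>b$.
Then $b\geq1$, and the image of $W$ in $(V/U)_\bfC$ has dimension at most $m-b-1$.
So $Y'=Y\cap U$ satisfies
\[
\dim Y'\geq(m-1)-(m-b-1)=b\geq1,\qquad \dim Y/Y'\leq m-b.
\]
Put $P=Y_\bfR\cap J_ZY_\bfR$.
If $Y'_\bfR\subset P$, then $J_ZY'_\bfR\subset Y_\bfR\cap U_\bfR=Y'_\bfR$, and $Y'$ is a non-zero complex subspace of $Y$.
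Otherwise $Y_\bfR=Y'_\bfR+P$, because $P$ has codimension one.
Then $(U+Y)_\bfR=U_\bfR+P$, so $U+Y$ is complex, of dimension at most $m+b<2m$.
Both cases contradict Lemma \ref{Y_lemma}.
\end{proof}

\section{The theta kernel}

In this section, we introduce a matrix of Taylor coefficients.
We show that it is very close to a matrix of smaller rank, and that it stays injective under small changes of the parameters.

\subsection{Approximation by matrices of small rank}
For $p=(p_1,p_2)\in\calT_n\times\calT_{n_2}$ and $x,y\in\bbC^n$, put
\[
\Theta_p(x,y)=\varphi_{p_1}(x+y)\,\varphi_{p_2}(\pr(x-y)).
\]
With $c_1$ as in Proposition \ref{zero_estimate}, define
\[
M_T(p)=\bigl(\partial_x^\alpha\partial_y^\beta\Theta_p(0,0)\bigr)_{|\alpha|\leq c_1T,\ |\beta|\leq T}.
\]
The columns are indexed by $\beta$, and their number is $\nu=\binom{T+n}{n}$.
We use the base points
\begin{align*}
p^\circ&=\bigl((1,z,\mathbf{1},0),\,(1,w,\mathbf{1},0)\bigr),\\
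p^*&=\bigl((1,z,\mathbf{1},-(4\pi\im z)^{-1}),\,(1,z',\mathbf{1},-(4\pi\im z')^{-1})\bigr),
\end{align*}
the second one in case (I) only.
From now on, $(p_0,A)$ is either $(p^\circ,2n)$ or $(p^*,2n-2)$.

Write $p_i=(\kappa_i,z_i,g_i,Q_i)$.
Then
\begin{equation}\label{kernel}
\Theta_p(x,y)=\kappa_1\kappa_2\,\theta(Z_p,\iota_+x+\iota_-y)\exp\bigl(q(x)+q(y)+\tp{y}Rx\bigr),
\end{equation}
where $q$ is a quadratic form and
\[
Z_p=\operatorname{diag}(z_1,z_2),\qquad \iota_\pm x=(g_1x,\pm g_2\pr x),\qquad R=Q_1-\tp{\pr}\,Q_2\pr.
\]
At $p^\circ$ we have $R=0$.
At $p^*$ the matrix $R$ has rank one, by the formula for the inverse of a block matrix.

\begin{prop}\label{low_rank}
For every $\lambda>0$ there is $c>0$ such that, for all large $T$, some matrix $M'$ satisfies
\[
\rank M'\leq\lambda\nu,\qquad \|M_T(p_0)-M'\|\leq\exp(-cT^A).
\]
\end{prop}
\begin{proof}
We multiply the two theta series as in the classical addition formula.
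Put $\gamma(j)=\exp(\pi\I sj^2)$ in case (II).
In case (I), put $\gamma(0)=1$ and $\gamma(j)=0$ for $j\neq0$.
Then
\[
\Theta_{p^\circ}(x,y)=\sum_{k,l\in\bbZ^n}\gamma(l_n)\exp\bigl(\pi\I z[k]+\pi\I z[l]+\tp{(k+l)}x+\tp{(k-l)}y\bigr).
\]
With $\mu=k+l$ and $\mu'=k-l$, this becomes
\[
\sum_{\mu\equiv\mu'\bmod 2}\gamma\Bigl(\frac{\mu_n-\mu_n'}{2}\Bigr)\exp\Bigl(\frac{\pi\I}{2}z[\mu]+\tp{\mu}x\Bigr)\exp\Bigl(\frac{\pi\I}{2}z[\mu']+\tp{\mu'}y\Bigr).
\]
If we fix $\mu_n$ and the class of $\mu$ modulo $2$, the partial sum is a function of $x$ times a function of $y$.
Since $\im z$ and $\im w$ are positive definite, the terms with $|\mu_n|>N$ contribute $O(\exp(-c'N^2))$ on the unit polydisc, for some $c'>0$.
Cauchy's inequalities now give a matrix $M'$ with
\[
\rank M'\leq2^n(2N+1),\qquad \|M_T(p^\circ)-M'\|\leq\exp(-c'N^2+O(T\log T)).
\]
For $p_0=p^\circ$, take $N$ to be the integer part of a small multiple of $T^n$.

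For $p_0=p^*$, we must multiply by $e^{q(x)}e^{q(y)}\sum_j(\tp{y}Rx)^j/j!$.
The terms with $j>T$ do not affect $M_T$.
Each remaining term is a function of $x$ times a function of $y$, because $R$ has rank one.
So we obtain the same error bound with $\rank M'\leq2^n(2N+1)(T+1)$.
Take $N$ to be the integer part of a small multiple of $T^{n-1}$.
Since $A\geq2$, the term $O(T\log T)$ is absorbed in both cases.
\end{proof}

\subsection{Injectivity}

\begin{prop}\label{injective}
For almost all $T$, the matrix $M_T(p)$ has rank $\nu$ at every $p$ with $\|p-p_0\|\leq e^{-T}$.
\end{prop}
\begin{proof}
In the coordinates $(\xi,\eta)$ attached to $Z_p$, put
\[
W(p)=\{(\iota_+x,\eta)\mid x\in\bbC^n,\ \tp{\iota_-}\eta=Rx\}\subset\bbC^{2m}.
\]
The maps $\iota_\pm$ are injective.
So $W(p)$ has dimension $m$, and it has a basis depending holomorphically on $p$ near $p_0$.

We first check that $W=W(p_0)\otimes_\bbC\bfC$ satisfies the hypotheses of Proposition \ref{stable}.
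Its image in $\bfC^m$ is $\Delta$.
A vector of $Y_\bfC$ has coordinates $\xi=\iota_+x$ with $x=2\pi\I(a+zb)$, and $\eta=(b,\pr b)$.
Since $b_n=0$, we have $\tp{\iota_-}\eta=0$.
So this vector lies in $W$ exactly when $Rx=0$.
At $p^\circ$ this gives $\dim(W\cap Y_\bfC)=2n-1\geq m-1$.
At $p^*$ it gives $\dim(W\cap Y_\bfC)\geq2n-2=m-1$.

Next suppose that $M_T(p)$ is not injective.
The factors $e^{q(x)}$ and $e^{q(y)}$ in \eqref{kernel} change $M_T(p)$ by invertible triangular matrices.
So there is a non-zero polynomial $P$ of degree at most $T$ such that
\begin{equation}\label{vanishing}
P(\partial_y)\bigl(\theta(Z_p,\iota_+x+\iota_-y)\exp(\tp{y}Rx)\bigr)\big|_{y=0}
\end{equation}
vanishes to order greater than $c_1T$ at $x=0$.
Put
\[
f(\xi,\eta)=P(\partial_y)\bigl(\theta(Z_p,\xi+\iota_-y)\exp(\tp{\eta}\,\iota_-y)\bigr)\big|_{y=0}.
\]
The functional equation of $\theta$ shows that $f\in R_{1,T}$.
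Its leading part in $\eta$ is $\theta(Z_p,\xi)P_{\mathrm{top}}(\tp{\iota_-}\eta)$, where $P_{\mathrm{top}}$ is the leading form of $P$; hence $f\neq0$.
The restriction of $f$ to $W(p)$ is \eqref{vanishing}.
So Proposition \ref{zero_estimate} gives an abelian subvariety $B$ of $A_{Z_p}$.

If the proposition is false, we obtain in this way points $p_T$ with $\|p_T-p_0\|\leq e^{-T}$, and subvarieties $B_T$, for almost all $T$.
We may assume that $b=\dim B_T<m$ is constant, and that the same alternative of Proposition \ref{zero_estimate} always holds.

Let $\psi_T$ be the projector onto $H_1(B_T,\bbQ)$ along its $E$-orthogonal complement.
It is an orthogonal projector for a Riemann form close to a fixed one, so its entries are bounded.
Their denominators divide the determinant of $E$ on $H_1(B_T,\bbZ)$, which is $(\deg_LB_T/b!)^2=O(T^{2m})$.
Thus $(\psi_T)$ defines an idempotent $\psi\in\Mat_{2m}(\bfQ)$ of trace $2b$.
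Since $p_T-p_0$ is negligible, $\psi$ commutes with $J_Z$.
Its image $U$ is therefore a proper complex subspace of dimension $2b$.

The two alternatives say that
\[
\dim(1-\psi_T)W(p_T)<m-b\qquad\text{or}\qquad(\mathbf{1}_m\ \ Z_{p_T})(1-\psi_T)W(p_T)=0.
\]
Each is expressed by the vanishing of minors, so it passes to $\bfC$.
We get $\dim(W\cap U_\bfC)>b$ or $W\subset U_\bfC+F$.
This contradicts Proposition \ref{stable}.
\end{proof}

\section{Algebraic independence}

In this section, we construct the auxiliary polynomials and prove the theorems of the introduction.

\subsection{Philippon's criterion}
We use the criterion of \cite{Ph1} in the following form.

\begin{thm}[Philippon]\label{criterion}
Let $\omega\in\bbC^e$ and $a>1$.
Suppose that there are arbitrarily large $\tau$ with the following property.
For every $S\in[\tau,\tau^a]$, there is a finite family of polynomials $P\in\bbZ[X_1,\ldots,X_e]$ of size at most $\tau$, with $|P(\omega)|\leq e^{-S/2}$, and without a common zero in the ball $\|\omega'-\omega\|\leq e^{-S}$.
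Then $\trdeg\bbQ(\omega)\geq a-1$.
\end{thm}

This is the Main criterion for algebraic independence of \cite[Chapter 8]{NP}, applied to the Zariski closure of $\omega$ over $\bbQ$.
One takes there $\sigma=8$, $U=\tau^a/4$, and degree and height bounds $O(\tau)$.
If the closure has dimension $k$, the criterion gives $\tau^a=O(\tau^{k+1})$.

\subsection{The main theorem}\label{proof_main}

\begin{thm}\label{main}
Let $n\geq2$ and $z\in\frakH_n$.
\begin{enumerate}
\item If $z$ is non-singular, then
\[
\trdeg K(z)K(z')\geq2n-1,\qquad\trdeg K^*(z)K^*(z')\geq2n-3.
\]
\item If \eqref{N} and the condition (II) of \S\ref{setting} hold for some $\calU$, then
\[
\trdeg K(z)K(z_s)\geq2n-1.
\]
This is the case when $z$ is non-singular and $s$ is a real irrational number that is not a Liouville number.
\end{enumerate}
\end{thm}
\begin{proof}
If $s$ is irrational and not a Liouville number, then $(1,s)$ is Diophantine, so $s\notin\bfQ$ for every $\calU$.
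By Lemma \ref{N_lemma}, we are therefore always in the setting of \S\ref{setting}.

Apply Proposition \ref{parameters} to the two components of $p_0$ and take the product.
This gives $\calV\subset\bbC^e$, a map $h$, and a point $\omega=h(p_0)$.
The coordinates of $\omega$ are algebraic over the field in question.
So it suffices to prove that $\trdeg\bbQ(\omega)\geq A-1$.

Take a large $T$ for which Proposition \ref{injective} holds.
By Leibniz's rule and Proposition \ref{parameters} (3), there is a positive integer $d_T=e^{O(T)}$ such that $d_TM_T(p)=M(h(p))$ near $p_0$.
Here $M$ is a matrix of integer polynomials of degree at most $D_T=O(T)$ and size $O(T\log T)$.
By Proposition \ref{low_rank}, we can write
\[
M(\omega)=M'+M'',\qquad\rank M'\leq2^{-e-1}\nu,\qquad\|M''\|\leq\exp(-cT^A)
\]
with a constant $c>0$.

\emph{Step 1: choice of rows.}
Among the minors of $M'$ of order $\rank M'$, choose one of largest absolute value, and let $I$ be its set of rows.
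By Cramer's rule, every row of $M'$ is a combination of the rows in $I$ with coefficients of absolute value at most one.
Let $M_I$ consist of the rows of $M$ in $I$.
Then, for every $v\in\bbC^\nu$,
\begin{equation}\label{rows}
\|M(\omega)v\|\leq\nu\|M_I(\omega)v\|+2\nu^2\exp(-cT^A)\|v\|.
\end{equation}

\emph{Step 2: Siegel's lemma.}
We solve $M_Iv=0$ identically, for a vector $v\in\bbZ[X_1,\ldots,X_e]^\nu$ of degree at most $D_T$.
There are $\nu\binom{D_T+e}{e}$ unknowns.
The number of equations is at most
\[
|I|\binom{2D_T+e}{e}\leq\frac{\nu}{2}\binom{D_T+e}{e}.
\]
So there is a solution $v\neq0$ whose entries have size $O(T\log T)$.

\emph{Step 3: removal of common zeros.}
We differentiate the coefficients, following a device of Chudnovsky \cite{Ch}; compare \cite{Di}.
Put $\tau=T(\log T)^2$, fix $a$ with $1<a<A$, and let $S\in[\tau,\tau^a]$.
For $\omega'\in\calV$ with $\|\omega'-\omega\|\leq e^{-S}$, choose a multi-index $\gamma$ of least length such that $v_\gamma=\partial^\gamma v/\gamma!$ does not vanish at $\omega'$.
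The entries of $v_\gamma$ and of $Mv_\gamma$ are integer polynomials of size $O(T\log T)$.

Applying $\partial^\gamma$ to $M_Iv=0$ shows that $M_Iv_\gamma$ vanishes at $\omega'$.
Therefore
\[
\|(M_Iv_\gamma)(\omega)\|\leq\exp(-S+O(T\log T)).
\]
By \eqref{rows}, for large $T$,
\[
\|(Mv_\gamma)(\omega)\|\leq e^{O(T\log T)}\bigl(e^{-S}+e^{-cT^A}\bigr)\leq e^{-S/2}.
\]
On the other hand, $\omega'=h(p)$ for some $p$ with $\|p-p_0\|=O(e^{-S})\leq e^{-T}$, by Proposition \ref{parameters} (1).
So $M(\omega')$ is injective, and $(Mv_\gamma)(\omega')\neq0$.

Take the entries of $Mv_\gamma$ for the finitely many $\gamma$ that arise in this way, together with fixed integer equations of $\calV$.
This family satisfies the hypotheses of Theorem \ref{criterion}.
Since $T$ can be taken arbitrarily large, $\trdeg\bbQ(\omega)\geq a-1$.
Letting $a$ tend to $A$ gives the theorem.
\end{proof}

\subsection{Applications}
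We first record a case in which the point $z'$ can be dropped.

\begin{cor}
If $z\in\frakH_n$ is non-singular and $z'=\tau\mathbf{1}_{n-1}$ with $\tau\in\frakH_1$, then $\trdeg K(z)\geq2n-4$.
\end{cor}
\begin{proof}
We have $K(z')\subset K(\tau)$.
Jacobi's differential equations for the theta constants give $\trdeg K(\tau)\leq3$.
Now apply Theorem \ref{main} (1).
\end{proof}

Let $q_{ij}$, $F_\alpha$, $K_t$ and $r_0$ be as in the introduction.

\begin{thm}\label{q_series}
Let $n\geq2$.
\begin{enumerate}
\item For every $t$ with $0<|t|<r_0$, one has $\trdeg K_tK_0\geq2n-1$.
\item If in addition $t$ is algebraic and $t/|t|$ is not a root of unity, then $\trdeg K_t\geq n$.
\item If $n\geq3$, then $\trdeg K_t\geq n$ for all $t\in[0,r_0)$ with at most one exception.
\end{enumerate}
\end{thm}
\begin{proof}
For $0<|t|<r_0$, define a symmetric matrix $z$ by
\[
z_{ii}=\frac{\log q_{ii}}{\pi\I}\quad(i<n),\qquad z_{ij}=\frac{\log q_{ij}}{2\pi\I}\quad(i<j),\qquad z_{nn}=\frac{\log t}{\pi\I},
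\]
with principal logarithms.
Completing the square gives $r_0=\exp(-\pi(\im z')^{-1}[\im u])$, so $z\in\frakH_n$.
We have $K_t=K(z)$ and $K_0=K(z')$.
The family $(\log q_{ij})$ is Diophantine, so $z$ is non-singular by Proposition \ref{examples} (4).
Theorem \ref{main} (1) gives (1).

For (2), put $s=-2\operatorname{Re}z_{nn}$, so that $z_s=-\overline{z}$.
Up to sign, $s$ is the quotient of a logarithm of $t/\overline{t}$ by $\pi\I$.
It is irrational by hypothesis, and it is not a Liouville number by \cite[Theorem 3.1]{Ba}.
The field $K(z_s)$ is the complex conjugate of $K(z)$, so the two fields have the same transcendence degree.
Theorem \ref{main} (2) gives $2\trdeg K_t\geq2n-1$.

For (3), let $0\leq t'<t<r_0$.
It suffices to show that $\trdeg K_tK_{t'}\geq2n-1$, since then the two fields cannot both have transcendence degree less than $n$.
For $t'=0$ this is (1).
For $t'>0$ we have $K_{t'}=K(z_s)$ with $s$ non-zero and purely imaginary.
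The last assertion of Proposition \ref{examples} shows that (II) holds, and Theorem \ref{main} (2) applies.
\end{proof}

\end{document}
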